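# Uniform Hölder bounds for degenerating complex Monge–Ampère equations

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $(X,\omega_X)$ be a compact connected Kähler manifold of dimension $n$ and volume one. Let $\pi:X\to Z$ be a surjective holomorphic map with connected fibres onto a normal compact Kähler space $(Z,\omega_Z)$ of dimension $m\ge1$. Put $\omega=\pi^*\omega_Z$ and $\omega_t=\omega+t\omega_X$ for $t\in(0,1]$. Given $0\le F\in L^p(X)$, $p>1$, of integral one, let $u_t$ be the bounded $\omega_t$-psh solution of
$$(\omega_t+dd^cu_t)^n=\Big(\int_X\omega_t^n\Big)F\,\omega_X^n,\qquad \sup_Xu_t=0.\tag{0.1}$$

Kołodziej and Tian [KT] studied (0.1) for a map onto a Kähler manifold $Y$. Stein factorization reduces their setting to ours. Indeed, a finite map pulls a Kähler class back to a Kähler class [GK], and changing the form within its class changes $u_t$ by a fixed smooth function up to a constant. They proved that $u_t$ is uniformly bounded when $F\in L^\infty$ and the singular set of $\pi$ satisfies an additional inequality. Both restrictions were removed in [EGZ2] and [DP].

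For a fixed Kähler form the solution is Hölder continuous [K], so one asks whether $u_t$ is uniformly bounded in a Hölder norm. This has been open even for $n=m$ and $t=0$; see [DGZ] and [GKSS, Problem 1]. In that case the solution is continuous [CC], and Hölder continuous away from the exceptional set [DDGHKZ]. Do and Vu [DV] obtained a logarithmic modulus when $Z$ is projective with isolated singularities and $-K_X$ is semipositive. Guo, Kołodziej, Song and Sturm [GKSS] proved Hölder continuity on smoothable projective klt varieties under a lower Ricci bound for the solution, and an extension to RCD spaces is announced in [GSS]. For $n>m$, Y. Li [L] bounded the fibrewise oscillation for Calabi–Yau fibrations over a curve whose fibres have canonical singularities.

We prove the uniform Hölder bound under a condition on $Z$ alone:
$$\text{there is a finite measure }\mu\text{ on }Z_{\rm reg},\text{ locally }e^{-\varphi}dV\text{ with }\varphi\text{ quasi-psh and } dd^c\varphi\ge-C\omega_Z.\tag{0.2}$$
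It holds if $Z$ is smooth, and hence for every map in [KT] with connected fibres. It also holds if $Z$ has klt singularities, if $X$ is Calabi–Yau, or if $\pi$ is the canonical fibration of a semiample $K_X$. Distances on $Z$ are measured in local embeddings.

**Theorem 1.** *Assume (0.2). There are $\alpha>0$, depending only on the geometric data and $p$, and $C$, depending also on $\|F\|_p$, such that*
$$\|u_t\|_{C^\alpha(X)}\le C\qquad\text{for all }t\in(0,1].$$
*Moreover, there are $\omega_Z$-psh functions $w_t$ with $\|w_t\|_{C^\alpha(Z)}\le C$ and*
$$0\le u_t-\pi^*w_t\le Ct\log(2/t)\quad\text{on }X.$$

For the applications, fix a projective resolution $\sigma:W\to Z$ that is an isomorphism over $Z_{\rm reg}$.

**Theorem 2.**

1. *Assume (0.2). A bounded $\omega_Z$-psh function whose Monge–Ampère measure has an $L^p$ density on $W$, $p>1$, is Hölder continuous on $Z$. In particular, Kähler–Einstein currents on compact Kähler klt pairs have Hölder continuous potentials.*
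2. *If $X$ is Calabi–Yau, the normalized potentials of the Ricci-flat metrics in $[\omega_t]$ are bounded in $C^\alpha(X)$. If $K_X$ is semiample of positive Kodaira dimension, so are the potentials of the normalized Kähler–Ricci flow as time tends to infinity.*

Part 1 proves the conjecture of [GGZ] on Kähler–Einstein potentials, whose smoothable case is in [GKSS]. We also show that the question of [DGZ] has a negative answer for general semipositive big forms, even for bounded densities. We do not know whether (0.2) can be dropped when $\omega$ is pulled back from a Kähler space, and our exponent is not explicit.

The proof starts from Demailly's Kiselman–Legendre regularization [D3], as does [DDGHKZ]. On $W$ this loses positivity, which is restored by adding a small pole along the exceptional divisor. Condition (0.2) lets us absorb that pole into a finite measure and then fill it in by an $L^2$ estimate at a suitably chosen scale. This step was suggested by the proof of the Ohsawa–Takegoshi theorem in [BL].

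Section 1 proves Theorem 1 and Section 2 proves Theorem 2. Section 3 verifies (0.2) in the cases listed above and gives the counterexample.

## 1. Proof of Theorem 1

We write $dd^c=i\partial\bar\partial$, $|E|$ for the volume of a set, and $u^r(y)=\sup_{B(y,r)}u$. Constants $C,N,N_0,\dots$ depend only on the geometric data and on the exponent $\gamma$ below. Constants $C_A$ may also depend on the number $A$ below, and "large" means larger than some $C_A$.

### Stability and regularization

Let $P$ be $X$ or $W$, and let $\theta$ be $\omega_t$ or $\sigma^*\omega_Z$ accordingly. Call a $\theta$-psh function $u$ *stable*, with constants $(A,\gamma)$, if $|u|\le A$ and every $\theta$-psh $v$ with $|\{v>u\}|\le1/A$ satisfies
$$v\le u+A\,|\{v>u\}|^\gamma .$$
By normality, $\omega_Z$-psh functions on $Z$ are the same as $\sigma^*\omega_Z$-psh functions on $W$, and we identify the two.

We use the uniform estimate of [EGZ1], [EGZ2], [DP] in the form [DGG, Theorem A]. If $0\le\theta\le C\omega_P$ and $\int\theta^{\dim P}>0$, the solution of the normalized equation with $L^q$ density, $q>1$, is bounded in terms of $P$, $C$, $q$ and the $L^q$ norm of the density only.

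**Lemma 1.** (i) *The functions $u_t$ are stable, with $\gamma=\gamma(n,p)$ and $A$ independent of $t$. If $n=m$, this includes $t=0$.*

(ii) *Let $u$ be stable, $L$ large, and $\eta=e^{-N_0L}$ with $N_0=4+2/\gamma$. If $G$ is $\theta$-psh and $G\le u^\eta+a$, then $G\le u+a+Le^{-L}$.*

*Proof.* (i) We follow the subsolution argument of [GLZ]. Write $u=u_t$ and $E=\{v>u\}$, and replace $v$ by $\max(u,v)$. We may assume that $|E|$ is positive and small. Then $\sup v$ is bounded, by the uniform $L^1$ bound for normalized $\theta$-psh functions.

Put $q=(1+p)/2$, $b=\|F\|_p|E|^{1/q-1/p}$ and $h=1_EF/b$, so that $\|h\|_q\le1$. Let $w$ solve (0.1) with density $h+1-\int h$. It is uniformly bounded. For $\delta=(2b)^{1/n}$ set
$$v'=(1-\delta)v+\delta(w+\inf u)\le v.$$
On $\{u<v'\}\subset E$, the Monge–Ampère measure of $v'$ is at least twice that of $u$. By the comparison principle the latter measure vanishes on this set. The domination principle [BEGZ] then gives $v'\le u$. Hence $v-u$ is at most a uniform multiple of $\delta$.

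(ii) Let $\phi$ be the sum of $u$ and a local potential of $\theta$, and let $\phi_R$ be its mean over coordinate balls of radius $R$. Then $\phi^r\le\phi_R+C_Ar/R$ and $\|\phi_R-\phi\|_1\le C_AR^2$. Taking $R=\sqrt r$ gives $\|u^r-u\|_1\le C_A\sqrt r$. Therefore $|\{u^\eta>u+e^{-L}\}|\le e^{-L/\gamma}$. Now apply stability to $G-a-e^{-L}$. ∎

We use three times the following gluing device from [D2]. Let $U_i'\Subset U_i$ be finite covers of a compact Kähler space, and let $\Omega$ be open. Suppose that $v_i$ is $\theta$-psh on $U_i\cap\Omega$ and that $|v_i-v_j|\le a$ on overlaps. Take smooth $\tau_i\le0$, equal to $0$ on $U_i'$ and to $-2$ near the complement of $U_i$. Then $v=\max_i(v_i+a\tau_i)$ satisfies
$$|v-v_i|\le a,\qquad \theta+dd^cv\ge-Ca\cdot(\text{Kähler form})\quad\text{on }\Omega.\tag{1.1}$$

Let $u$ be $\theta$-psh on $P$ with $|u|\le A$. Let $L$ and $\eta$ be as in Lemma 1, and let $e^{-L}\le c\le1$. In a chart where $\theta=dd^c\rho_i$, put
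$$H_i(y,r)=\sup_{|z-y|\le r}(u+\rho_i)(z)-\rho_i(y),\qquad v_i(y)=\inf_{0<r\le\eta}\big(H_i(y,r)+c\log(1/r)\big).$$
The function $H_i$ is convex in $\log r$, is at least $u(y)$, and differs from $\sup_{|z-y|\le r}u$ by at most $Cr$. By Kiselman's minimum principle, $v_i$ is $\theta$-psh. Balls in different charts are comparable, so $|v_i-v_j|\le Cc$. Gluing gives the *regularization* $v$ of $u$, which satisfies
$$\theta+dd^cv\ge-A_0c\,\omega_P,\qquad|v-v_i|\le Cc,\qquad u-Cc\le v\le u^\eta+CcL.\tag{1.2}$$
Here $A_0\ge1$ depends only on the geometry.

### Estimates along fibres

For one-parameter families, estimates of the following type appear in [DGG].

**Lemma 2.** *Let $f:P\to Z$ be a holomorphic map from any compact connected Kähler manifold, and let $S=f(P)$. There is an analytic set $S'\subsetneq S$ with the following property. Let $x\in S\setminus S'$ and $\beta=\min(1/2,d(x,S'))$. Then $f^{-1}(x)$ is smooth and has at most $C$ components. For each component $V$, of dimension $d$, every $\omega_P$-psh function $\phi$ on $V$ satisfies*
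$$\int_Ve^{(\sup_V\phi-\phi)/C}\omega_P^d\le\beta^{-C}.\tag{1.3}$$

*Proof.* Let $S'$ be the union of $S_{\rm sing}$ and the image of the set where $df$ has rank less than $\dim S$. The fibres over $S\setminus S'$ are smooth and all have the same volume. Lelong's lower volume bound then bounds the number of components. Assume $d\ge1$.

By Łojasiewicz's inequality, at each point of $V$ some minor of $df$ of order $\dim S$ has modulus at least $\beta^C$. So $V$ is a graph of bounded slope at scale $\beta^C$, for a larger $C$. Chaining at most $\beta^{-C}$ balls gives
$$\inf_a\int_V|\chi-a|\le\beta^{-C}\int_V|\nabla\chi|\tag{1.4}$$
for Lipschitz functions $\chi$.

Next we choose charts that do not degenerate. By Bishop's theorem, the manifolds $V$ form a relatively compact family of cycles. Near a point of a limit cycle, and in generic linear coordinates, all projections to coordinate $d$-planes are finite. They remain branched coverings of bounded degree for nearby cycles. By compactness, each $V$ therefore has at most $C$ open subsets $V_i$ with branched coverings $q_i:V_i\to\mathbb B$ of the unit ball of $\mathbb C^d$ such that:

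- $\deg q_i\le C$ and $|dq_i|\le C$;
- $\omega_P$ has a potential on $V_i$ bounded by $C$;
- the sets $V_i'=q_i^{-1}(\frac12\mathbb B)$ cover $V$, and $\omega_P^d\le C\sum_i1_{V_i'}\,q_i^*dV$.

By approximation we may take $\phi$ smooth. For $\chi=\min((\phi-s)_+,T)$, integration by parts gives
$$\int_Vd\chi\wedge d^c\chi\wedge\omega_P^{d-1}=-\int_V\chi\,dd^c\phi\wedge\omega_P^{d-1}\le CT.\tag{1.5}$$

Fix $i$, and let $\phi_1\ge\phi_2\ge\cdots$ be the values of $\phi$ on the fibres of $q_i$, counted with multiplicity. They are continuous on $\mathbb B$ and locally Lipschitz off the branch locus, which is removable for $W^{1,2}$. By (1.5), any truncation of $\phi_j$ of height $T$ has Dirichlet integral at most $CT$. Let $a_j$ be a median of $\phi_j$. The Sobolev inequality gives $|\{|\phi_j-a_j|\ge T\}|\le CT^{-\kappa}$ for some $\kappa>1$. Hence $\|\phi_j-a_j\|_{L^1(\mathbb B)}\le C$.

Each sum $\phi_1+\dots+\phi_j$ is within $C$ of a psh function, namely the sum of the $j$ largest values of $\phi$ plus the potential. The submean inequality and Skoda's theorem, applied to these sums, give
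$$\phi_1\le a_1+C\ \text{ on }\tfrac12\mathbb B,\qquad\int_{\frac12\mathbb B}e^{|\phi_j-a_j|/C}dV\le C.$$
Let $\mathcal A$ be the set of all these medians, for all $i$. It has at most $C$ elements, and
$$\sup_V\phi\le\max\mathcal A+C,\qquad\int_Ve^{\operatorname{dist}(\phi,\mathcal A)/C}\omega_P^d\le C.$$

It remains to show that $\mathcal A$ has diameter at most $C\log(1/\beta)$. Let $a<b$ be consecutive elements with $b-a\ge2$, and take $\chi$ as above with $s=(a+b-1)/2$ and $T=1$. Each of the sets $\{\chi=0\}$ and $\{\chi=1\}$ has volume at least $1/C$. The gradient of $\chi$ vanishes outside a set of volume $Ce^{-(b-a)/C}$. Now (1.4), (1.5) and the Schwarz inequality give $b-a\le C\log(1/\beta)$. ∎

Since $V\cap B(y,r)$ has volume at least $r^{2d}/C$, (1.3) implies
$$\sup_V\phi\le\sup_{V\cap B(y,r)}\phi+C\log\frac1{r\beta},\qquad y\in V,\ r\le1.\tag{1.6}$$

The next lemma is a uniform analytic counterpart of Izumi's inequality [I].

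**Lemma 3.** *There is $N\ge1$ such that, for every bounded $\omega_Z$-psh $u$, every $y\in W$ and all $r\le1/C$,*
$$\sup_{B_Z(\sigma y,\,r^N)}u\le u^r(y)+Cr.$$

*Proof.* Take a Stein chart $U$ containing a ball of fixed radius about $\sigma y$, and a potential $\rho$ of $\omega_Z$ on $U$ with $\rho(\sigma y)=0$. Put
$$\Omega=\sigma^{-1}\{z\in U:\ u+\rho<u^r(y)+Cr\}.$$
This set is locally pseudoconvex in $W$, is a union of fibres, and contains $B(y,r)$. We must show that it contains every $y'$ with $d(\sigma y,\sigma y')\le r^N$.

Let $\delta=\min(1,d(\cdot,W\setminus\Omega))$. Oka's lemma in charts and (1.1) give a $C\omega_W$-psh function $\phi$ on $\Omega$ with $|\phi+\log\delta|\le C$.

Define analytic sets $Z=Z_0\supset Z_1\supset\dots\supset Z_l=\emptyset$, independent of $u$, as follows. Resolve the irreducible components of $\sigma^{-1}(Z_j)$ by compact Kähler manifolds $P$, and apply Lemma 2 to the maps $P\to Z$. Let $Z_{j+1}$ be the union of the resulting sets $S'$ and of those images that have dimension less than $\dim Z_j$.

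Let $x\in Z_j\setminus Z_{j+1}$ and $\beta=\min(1/2,d(x,Z_{j+1}))$. The connected set $\sigma^{-1}(x)$ is a union of at most $C$ images of manifolds $V$ as in Lemma 2. Suppose it lies in $\Omega$. On $B(y_1,\delta(y_1)/2)$ we have $\phi\le C-\log\delta(y_1)$. Applying (1.6) along a chain of these images, we obtain
$$\delta(y_1')\ge(\beta\,\delta(y_1))^C\qquad\text{for all }y_1,y_1'\in\sigma^{-1}(x).\tag{1.7}$$

Put $\epsilon_l=r$, $\epsilon_j=\epsilon_{j+1}^{N_1}$ and $N=N_1^l$. Let $j<l$ be the largest index with $d(\sigma y,Z_j)\le\epsilon_j$. Since $d(\sigma y,\sigma y')\le\epsilon_j$, Łojasiewicz's inequality on $W\times W$ gives points $y_1,y_1'$ in a common fibre over some $x\in Z_j$, with
$$d(y,y_1)+d(y',y_1')\le C\epsilon_j^{1/C}.$$
If $N_1$ is big enough, then $\delta(y_1)\ge r/2$ and $d(x,Z_{j+1})\ge\epsilon_{j+1}/2$. So (1.7) gives $\delta(y_1')\ge\epsilon_{j+1}^C$. Increasing $N_1$ if necessary, this exceeds $d(y',y_1')$. Hence $y'\in\Omega$. ∎

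### The estimate on $Z$

From now on assume (0.2). Fix finite covers $U_i''\Subset U_i'\Subset U_i$ of $Z$, where $U_i$ is the intersection of $Z$ with a ball in a local embedding. Write $\omega_Z=dd^c\rho_i$ near $\overline{U_i}$.

Write $\sigma^*\mu=g\,\omega_W^m$. Then for some $\epsilon_0>0$,
$$g^{1+\epsilon_0}+g^{-\epsilon_0}\in L^1(W).\tag{1.8}$$
To see this, choose holomorphic functions on $U_i$ with $\zeta=dz_1\wedge\dots\wedge dz_m\not\equiv0$. The function $\phi=\log(|\zeta|^2/\mu)+C\rho_i$ is psh on the regular part, so by normality it extends to a psh function on $U_i$. Locally on $W$, $g$ is thus comparable to $|s|^2e^{-\phi}$ with $s$ holomorphic. This gives the negative power in (1.8), and the strong openness theorem [GZ] gives the positive one.

The submean inequality for a small power of $|f|$, together with Hölder's inequality and (1.8), gives
$$|f(x)|^2\le r^{-C}\int_{B_W(y,r)}|f|^2d\mu,\qquad\sigma y=x,\tag{1.9}$$
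for holomorphic $f$ and small $r$. In particular, $\mu(B_Z(x,r))\ge r^C$.

We use Hörmander's estimate [D1] in the following form. Let $\Phi$ be quasi-psh on $U_i$, with $dd^c(\Phi+\varphi)\ge\Theta$ for a Kähler form $\Theta$ on the regular part. Let $\chi$ be a cut-off function and let $f_0$ be holomorphic near its support. If the right-hand side below is finite, there is $h$ such that $\chi f_0-h$ is holomorphic on $U_i$ and
$$\int_{U_i}|h|^2e^{-\Phi}d\mu\le C\int_{U_i}|f_0|^2|\bar\partial\chi|^2_\Theta\, e^{-\Phi}d\mu.\tag{1.10}$$
One solves on the Stein manifold obtained by removing a hypersurface containing the singular set. The function $\chi f_0-h$ then extends across the regular points of $U_i$ because it is locally square integrable, and across the singular set by normality.

**Lemma 4.** *Let $u$ be a stable $\omega_Z$-psh function and let $k$ be large. For $f\in\mathcal O(U_i)$ and $x\in U_i'$,*
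$$|f(x)|^2e^{-k(u+\rho_i)(x)}\le k^C\int_{U_i}|f|^2e^{-k(u+\rho_i)}d\mu.$$

*Proof.* Let $b_i=k^{-1}\log\sup|f|^2-\rho_i$, where the supremum is over all $f$ for which the integral is at most one. This function is $\omega_Z$-psh on $U_i$.

We compare the $b_i$ as in [D2]. Let $x\in U_i'\cap U_j'$. On a ball of fixed radius about $x$ we have $\rho_i-\rho_j=2\operatorname{Re}a$ with $a$ holomorphic. Apply (1.10) on $U_j$ to $f_0=fe^{-ka}$, with a cut-off in that ball, and with
$$\Phi=k(u+\rho_j)+C\rho_j+C\log|z-x|.$$
For a suitable uniform $C$, the measure $e^{-\Phi}\mu$ has infinite mass near $x$, so $h(x)=0$. It follows that $b_i(x)\le b_j(x)+C/k$.

By (1.1) there is a $(1+C/k)\omega_Z$-psh function $b$ with $|b-b_i|\le C/k$ on $U_i'$. Put $L=\log k$. Inequality (1.9) with $r=\eta$ gives $b\le u^\eta+CL/k$ on $W$. Lemma 1(ii), applied to $b/(1+C/k)$, gives $b\le u+CL/k$. This is the assertion. ∎

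**Proposition 5.** *A stable $\omega_Z$-psh function $u$ satisfies $\|u\|_{C^{\alpha_0}(Z)}\le C_A$, where $\alpha_0>0$ depends only on the geometric data and $\gamma$.*

*Proof.* Since $\sigma$ is projective, we can choose $\omega_W$ and a quasi-psh function $\psi\le0$ with $\sigma^*\omega_Z+dd^c\psi\ge\omega_W$. By (1.8) and Skoda's theorem there is $a\in(0,1]$ such that
$$\nu=e^{-aA_0\psi}\mu$$
is finite. Rescale $\mu$ so that $\nu$ has mass one. With $N$ from Lemma 3, set
$$\kappa=\frac a{24N^2},\qquad\epsilon=\frac\kappa6,\qquad Q=\frac a\epsilon.$$

*Step 1: choice of scale.* Fix $x\in U_i''$ and write $B_T=\{z\in U_i:|z-x|<e^{-T}\}$. Define $\lambda(T)$ by
$$e^{\lambda(T)T}=\sup\Big\{|f(x)|^2:\ f\in\mathcal O(B_T),\ \int_{B_T}|f|^2d\nu\le1\Big\}.$$
Taking $f=1$, and using (1.9) with $\nu\ge\mu$, we get $0\le\lambda(T)\le C$ for large $T$.

Let $L$ be large, and let $N_2\ge8NN_0$ be a constant to be fixed below. No constant $C$ will depend on $N_2$. Because $\lambda$ is bounded, one of the numbers $T=Q^jN_2L$, $0\le j\le C/\epsilon$, satisfies
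$$\lambda(QT)\le\lambda(T)+\epsilon.\tag{1.11}$$
Fix this $T$. Then $N_2L\le T\le N_3L$, with $N_3$ independent of $x$ and $L$. Put
$$T_1=\frac T{8N},\qquad c=\frac1{T_1}\Big(\sup_{B_{T_1}}u-u(x)\Big).$$
We claim that $c<e^{-L}$. This gives $u-u(x)\le N_3Le^{-L}$ on $B_{N_3L}$ for every $x$ and every large $L$, which proves the proposition for any $\alpha_0<1/N_3$.

Suppose instead that $c\ge e^{-L}$. Since $c\le2A/T_1$, we have $A_0c\le1/2$. The number $k=a/c$ is large and is at most $e^L$.

*Step 2: the regularization near $x$.* Let $v$ be the regularization (1.2) of $u$ on $W$, with these $c$ and $L$. We show that
$$\kappa T\le k\,(v-u(x))\le aT\qquad\text{on }\sigma^{-1}(B_T).\tag{1.12}$$
For $y\in\sigma^{-1}(B_T)$, choose a chart containing $y$ and put
$$\phi(s)=H_j(y,e^{-s})+cs-u(x),\qquad s\ge N_0L.$$
This function is convex, and $v(y)-u(x)$ differs from $\inf\phi$ by at most $Cc$.

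For $s=T_1+C$, the ball of radius $e^{-s}$ about $y$ is mapped into $B_{T_1}$. Hence $\phi(T_1+C)\le3cT_1$, which gives the upper bound in (1.12).

For $s\le4T_1$ we have $2Ns\le T$, so Lemma 3 gives
$$H_j(y,e^{-s})\ge\sup_{B_{2Ns}}u-C\eta.$$
Thus $\phi(s)\ge cT_1-C\eta$ when $s\le T_1/2N$, and $\phi(s)\ge cs-C\eta$ for all $s\le4T_1$. As $\eta\le c$, we get $\phi(4T_1)>\phi(T_1+C)$, so by convexity $\phi$ increases beyond $4T_1$. Therefore $v(y)-u(x)\ge cT_1/3N$, which is the lower bound in (1.12).

*Step 3: a psh weight.* By (1.2), the function $G=(1-A_0c)v+A_0c\,\psi$ is $\omega_Z$-psh and satisfies $G\le u^\eta+CcL$. Lemma 1(ii) gives $kG\le ku+CL$. Also $|v|\le CL$, so
$$|kG-kv-aA_0\psi|\le CL.$$
Put $\rho=\rho_i-\rho_i(x)$ and $\Phi_0=k(\rho+G-u(x))$. On $B_T$ we have $k|\rho|\le C$. By (1.12),
$$e^{-aT-CL}\,\nu\le e^{-\Phi_0}\mu\le e^{-\kappa T+CL}\,\nu\qquad\text{on }B_T.\tag{1.13}$$

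*Step 4: filling the pole.* Choose $f_0\in\mathcal O(B_T)$ with $f_0(x)=1$ and $\int_{B_T}|f_0|^2d\nu=e^{-\lambda(T)T}$. Let $\chi$ be a standard cut-off supported in $B_T$ and equal to $1$ on $B_{T+1}$. Put $\tau=\lambda(T)+2\epsilon$ and
$$\Phi=\Phi_0+C\rho+\tau\log|z-x|+\frac\epsilon2\log\big(|z-x|^2+e^{-2T}\big).$$
Let $\Theta$ be $\omega_Z$ plus $dd^c$ of the last term. On $B_T$ we have $\Theta\ge C^{-1}e^{2T}dd^c|z|^2$, so $|\bar\partial\chi|_\Theta\le C$. By (1.10) and (1.13), there is $h$ such that $f=\chi f_0-h$ is holomorphic on $U_i$ and
$$I:=\int_{U_i}|h|^2e^{-\Phi}d\mu\le e^{CL-\kappa T+(\tau+\epsilon)T-\lambda(T)T}=e^{CL-\kappa T/2}.$$

On $B_{QT}$ the function $h$ is holomorphic, and $e^{-\Phi}\mu\ge e^{-CL-aT+\tau QT}\nu$. By (1.11) and the choice of $Q$,
$$|h(x)|^2\le e^{\lambda(QT)QT}\,e^{CL+aT-\tau QT}\,I\le e^{CL}I\le e^{CL-\kappa T/2}.$$
So $|f(x)|\ge1/2$ if $N_2$ is big enough.

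On the other hand, $\Phi\le\Phi_0+C$, $kG\le ku+CL$ and $\lambda(T)\ge0$. Using (1.13) for the term $\chi f_0$, we find
$$\int_{U_i}|f|^2e^{-k(\rho+u-u(x))}d\mu\le e^{CL}\big(e^{-\kappa T}+I\big)\le e^{CL-\kappa T/2}.$$
Lemma 4 now gives $1/4\le e^{CL-\kappa T/2}$. Since $T\ge N_2L$, this is false for $N_2$ big enough. The claim follows. ∎

### The collapsing family

Write $u=u_t$, which is stable by Lemma 1, and define
$$w=w_t=\sup\{v\in PSH(Z,\omega_Z):\ \pi^*v\le u\}.$$
Its upper semicontinuous regularization satisfies the constraint almost everywhere, hence everywhere. So $w$ is $\omega_Z$-psh, $-A\le w\le0$, and $\pi^*w\le u$.

The density of $\omega^m\wedge\omega_X^{n-m}$ is locally comparable to a sum of squared moduli of holomorphic functions, so a negative power of it is integrable. Hölder's inequality gives
$$|E|\le C\Big(\int_E\omega^m\wedge\omega_X^{n-m}\Big)^{1/C},\qquad E\subset X.\tag{1.14}$$
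In particular, $|\pi^{-1}E|\le C|\sigma^{-1}E|^{1/C}$ for $E\subset Z$.

If $v$ is $\omega_Z$-psh, then $\pi^*v$ is $\omega_t$-psh and $\{\pi^*v>u\}\subset\pi^{-1}\{v>w\}$. Stability of $u$ and the definition of $w$ therefore show that $w$ is stable, with constants $(C_A,\gamma/C)$. By Proposition 5,
$$\|w\|_{C^{\alpha_0}(Z)}\le C_A.\tag{1.15}$$

**Lemma 6.** *On $X$ we have $u-\pi^*w\le Ct\log(1/t)+C_At$.*

*Proof.* We may assume that $1/t$ is large. Put $d=n-m$, and apply Lemma 2 to $\pi$. On $Z^\circ=Z\setminus S'$, let $\bar u$ be the mean of $u$ over the fibres with respect to $\omega_X^d$. Pushing forward $(\omega_t+dd^cu)\wedge\omega_X^d\ge0$ gives
$$\omega_Z+t\Xi+dd^c\bar u\ge0,$$
where $\Xi$ is $\pi_*\omega_X^{d+1}$ divided by the volume of a fibre.

Resolving the meromorphic map from $X$ to $W$ shows that $\Xi$ extends to a closed positive current on $W$. The $dd^c$-lemma and the inequality $\omega_W\le\sigma^*\omega_Z+dd^c\psi$ give a function $\psi_1\le0$, independent of $t$, with
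$$0\le\Xi\le C\omega_Z+dd^c\psi_1.$$
Thus $v=(\bar u+t\psi_1)/(1+Ct)$ is $\omega_Z$-psh on $Z^\circ$. It is bounded above, so it extends to $Z$.

Fix $N'=2+2/\gamma+4n/\alpha_0$. On each fibre, $u/t$ is $\omega_X$-psh. Consider the fibres at distance at least $t^C$ from $S'$. By (1.3) and the inequalities of Jensen and Chebyshev, we have $|u-\pi^*\bar u|\le C't\log(1/t)$ on such a fibre outside a subset of volume $t^C$. Here $C$ may be chosen freely, and $C'$ depends on it. The $t^C$-neighbourhood of $S'$ has volume at most a fixed positive power of $t^C$. By Skoda's theorem, $\pi^*\psi_1\ge-C'\log(1/t)$ outside a set of volume $t^C$. With Fubini's theorem and (1.14), we conclude that
$$|u-\pi^*v|\le Ct\log(1/t)\quad\text{outside a set $E$ with }|E|\le t^{N'}.$$

Stability gives $\pi^*v\le u+Ct\log(1/t)$ everywhere, and hence $v\le w+Ct\log(1/t)$. So $u\le\pi^*w+Ct\log(1/t)$ outside $E$. For any $y\in X$, apply the submean inequality on the ball of radius $r=t^{2/\alpha_0}$ about $y$. By (1.15),
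$$u(y)\le w(\pi y)+Ct\log(1/t)+C_A\big(r^{\alpha_0}+t^{N'}r^{-2n}\big).$$
The last term is at most $C_At^2$. ∎

*End of the proof of Theorem 1.* Let $L$ be large and put $c=e^{-L}$. It suffices to show that $u^r-u\le CLe^{-L}$ on $X$ for $r=e^{-CL}$. We distinguish two cases.

**Case 1: $t<2A_0c$.** The inequality follows from (1.15) and Lemma 6.

**Case 2: $t\ge2A_0c$.** Let $v$ be the regularization (1.2) of $u$ on $X$, and put $\delta=A_0c/t\le1/2$. Since $\omega_t+dd^c\pi^*w\ge t\omega_X$, the function
$$G=(1-\delta)v+\delta\,\pi^*w$$
is $\omega_t$-psh. It satisfies $G\le u^\eta+CcL$, so Lemma 1(ii) gives $G\le u+CcL$. By Lemma 6 and the inequality $\log(1/t)\le L$,
$$(1-\delta)(v-u)\le CcL+\delta(u-\pi^*w)\le CcL.$$
Hence for each $y$ there is $r\le\eta$ with
$$\big(H_i(y,r)-u(y)\big)+c\log(1/r)\le CcL.$$
Both terms are nonnegative. Therefore $r\ge e^{-CL}$ and $H_i(y,r)-u(y)\le CcL$, as required.

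The second assertion of Theorem 1 is (1.15) together with Lemma 6. ∎

## 2. Proof of Theorem 2

For part 1, apply Lemma 1(i) with $X=W$ and $t=0$, and then Proposition 5. A Kähler–Einstein current on a klt pair has a bounded potential that solves $(\omega_Z+dd^cu)^m=e^{\lambda u}\mu$, where $\mu$ is an adapted measure [EGZ1]. This measure satisfies (0.2) by Example 1 below. It has an $L^p$ density on $W$ by (1.8), so the first statement applies.

For part 2, condition (0.2) holds by Example 2 below. The Ricci-flat potentials solve (0.1) with a fixed smooth $F$, so Theorem 1 applies to them.

For the flow, choose $\omega=\pi^*\omega_Z\in-c_1(X)$ and a smooth volume form $\Omega$ with $\operatorname{Ric}\Omega=-\omega$. The metric at time $s$ is $e^{-s}\omega_X+(1-e^{-s})\omega+dd^c\phi$, and its volume form is $e^{-(n-m)s}e^{\phi+\dot\phi}\Omega$. Both $\phi$ and $\dot\phi$ are uniformly bounded [ST2]. As observed in [KT, §2], for $s\ge1$ the function $\phi/(1-e^{-s})$ solves (0.1), up to an additive constant, with $t=1/(e^s-1)$ and a uniformly bounded density. Theorem 1 applies again. ∎

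By the Arzelà–Ascoli theorem, the weak convergence of these families proved in [To] and [ST1] improves to convergence of the normalized potentials in $C^{\alpha'}(X)$ for every $\alpha'<\alpha$. This includes the singular fibres.

## 3. Examples

**Example 1.** If $(Z,\Delta)$ is a klt pair with $\Delta$ effective, an adapted measure has finite mass. Its Ricci current is a smooth form plus $[\Delta]$, so (0.2) holds.

It is enough for such a $\Delta$ to exist locally. Choose $l$ so that $l(K_Z+\Delta)$ is trivial on each set of a finite cover, and let $\xi_{ij}$ be local generators of the reflexive sheaf $\mathcal O_Z(-lK_Z)$. The measures $(\sum_j|\xi_{ij}|^2)^{-1/l}$ have psh weights and are comparable on overlaps. They are dominated by local adapted measures, so they have finite mass. Gluing their weights as in (1.1) gives (0.2).

**Example 2.** Suppose that $X$ has a smooth volume form $\Omega$ with $\operatorname{Ric}\Omega\ge-C\omega$. Then $\mu=\pi_*\Omega$ satisfies (0.2).

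Indeed, over $Z^\circ$ this measure is the $L^2$ metric on $\pi_*(K_{X/Z}\otimes K_X^{-1})=K_Z^{-1}$. Berndtsson's theorem [B] says that, for a proper Kähler submersion, the direct image of the relative canonical bundle twisted by a semipositive line bundle is semipositive. Applied locally to the metric $e^{-C\rho_i}\Omega$ on $K_X^{-1}$, it gives $dd^c\varphi\ge-C\omega_Z$ on $Z^\circ$. Since $\mu\ge\omega_Z^m/C$, the weight $\varphi$ is locally bounded above on $Z_{\rm reg}$, and the inequality extends there.

Finally, we show that semipositivity of the background form is not enough.

**Proposition 7.** *There are a projective threefold $X$, a smooth closed form $\omega\ge0$ with $\int_X\omega^3>0$, and a bounded $\omega$-psh function $u$ such that $(\omega+dd^cu)^3$ has bounded density and $u$ is not Hölder continuous. In fact, its modulus of continuity is at least $1/(C|\log r|)$ for small $r$.*

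*Proof.* On $T=\mathbb C^2/\mathbb Z[i]^2$, let $\theta=i\,d\ell\wedge d\bar\ell$, where $\ell=z_1-\sqrt2\,z_2$. Each leaf $\{\ell=\text{const}\}$ is a dense image of $\mathbb C$. Let $\mathcal L$ be a hermitian line bundle on $T$ whose curvature $\omega_T$ is Kähler. Let $q:X\to T$ be the $\mathbb P^1$-bundle that compactifies $\mathcal L^{-1}$. Write $E$ for the zero section and $s$ for the logarithm of the squared norm. The form
$$\omega=q^*\theta+dd^c\log(1+e^s)$$
extends smoothly to $X$. It is semipositive, is Kähler off $E$, and restricts to $\theta$ on $E$.

Let $\phi\ge0$ be a smooth function on $T$ that vanishes only at $0$ and has nondegenerate Hessian there. Let $u$ be the largest $\omega$-psh function below $q^*\phi$. Then $0\le u\le q^*\phi$. By [Be], the Monge–Ampère measure of the envelope of a smooth function, in a nef and big class, is that of the function itself restricted to the contact set. Thus $(\omega+dd^cu)^3$ has bounded density.

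On each leaf in $E$, the function $u$ is bounded and subharmonic, hence constant. Each leaf comes arbitrarily close to $0$, so $u=0$ on $E$.

For $0<\tau\le1$, let $g_\tau$ be the largest $(\theta+\tau\omega_T)$-psh function below $\phi$. The same theorem gives
$$\tau/C\le\int_T(\theta+\tau\omega_T)^2\le C\,|\{\phi\le\max g_\tau\}|\le C(\max g_\tau)^2.$$
So $g_\tau(y_\tau)\ge a\sqrt\tau$ at some point $y_\tau$, with $a>0$ independent of $\tau$.

The function $q^*g_\tau+\tau s-\log(1+e^s)$ is $\omega$-psh and lies below $q^*\phi$, so it lies below $u$. For very negative $s$, take $\tau=a^2/4s^2$. At the points over $y_\tau$ at level $s$ we get
$$u\ge\frac{a^2}{4|s|}-e^s.$$
These points are within $Ce^{s/2}$ of $E$, where $u$ vanishes. ∎
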